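# Bosonization of Fermi Liquids across the Pomeranchuk Instability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the particle-hole excitations of a Fermi gas in the mean-field limit evolve as free bosons, in every dimension $d\ge2$ and for finite-rank Landau interactions of any strength and sign. For a Pomeranchuk instability with growth rate $\gamma$ this description ends at the time $\frac{d+1}{2\gamma}\ln k_F+O(1)$. At that time the fermion bilinears become nonlinear functions of the same bosons, and the exact evolution converges to an average over histories of the shape of the Fermi Surface. Each history solves the nonlinear Landau equation. Its probability is given by the initial wave function of the bosons.

---

The idea that the excitations of a Fermi Sea are bosons goes back to Tomonaga, and in one dimension Mattis and Lieb turned it into an exact statement [1]. Luther [2], Haldane, and Houghton and Marston [3] took it to higher dimensions. Castro Neto and Fradkin [4] gave it a geometrical form. After replacing the commutators of particle-hole operators by their values in the Fermi Sea, they identified boson coherent states with small deformations of the Fermi Surface. They then wrote a Gaussian path integral over the histories of its shape, whose saddle point is the linear Landau equation. Nonlinear actions for finite deformations have since been constructed [5]. These works do not bound the difference between the bosonized and the exact evolution.

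Error bounds are available in the mean-field limit. There the Vlasov equation [6] and the Hartree-Fock equation [7] have been derived for times that are short compared with $\ln k_F$, and bosonization has given rigorous results on the correlation energy [8,9]. For the dynamics of the bosons, the strongest result known to us is that of Benedikter, Nam, Porta, Schlein and Seiringer [10]. They approximate in norm the evolution of states with a few bosons above an approximate ground state. They work in three dimensions, with a pair potential whose Fourier transform is nonnegative and compactly supported. The bosons are then stable, and the Fermi Surface does not move by a finite amount.

The sum over histories should matter at leading order when the Fermi Surface is unstable in the sense of Pomeranchuk [11]. Small deformations then grow exponentially [12]. One expects zero-point motion to start the growth and to act as a classical random initial condition. This picture is familiar from cosmology [13], and it is the ansatz of the stochastic mean-field theory of nuclear matter [14]. Related results exist for a single wave packet at a hyperbolic point [15] and for classical particles near an unstable Vlasov equilibrium [16]. We know of no derivation from the Schrödinger equation of many fermions.

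The purpose of this article is to give that derivation. Our first result, eq. (28), proves the bosonization of Ref. [4] with an explicit error, for stable and unstable liquids alike. In the unstable case it holds up to a logarithmic time that we determine to within $O(1)$. Our main result, eq. (35), is a bosonization formula that holds at that time, when the linear theory and Hartree-Fock theory both fail. It identifies the histories of the Fermi Surface that occur, and their probabilities.

The central ingredient is an estimate which shows that the excitation energy grows at no more than the linear rate. In classical instability proofs [17] one follows a solution until it first leaves a small neighborhood of the equilibrium. A quantum state has no such exit time. We use in its place the resolvent of a Lyapunov operator, taken at a moving spectral parameter. The other ingredients are a bound of the particle-hole operators by the kinetic energy, with no logarithmic loss, and a classification of the classical solutions that emerge from the Fermi Sea.

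We consider $N$ spinless fermions on the torus $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, with $d\ge2$. The Fermi Sea $\Omega$ fills the $N$ momenta $k\in\mathbb Z^d$ with $|k|<k_F$. Every closed shell is obtained with $k_F^2\in\mathbb N+\frac12$, and we let $k_F\to\infty$ through these values. There are two small parameters,

$$\hbar=k_F^{-1},\qquad \varepsilon=(\hbar/N)^{1/2}\asymp k_F^{-(d+1)/2}. \tag{1}$$

A *symbol* is a real function $a(x,p)=\sum_q a_q(p)e^{iq\cdot x}$, where the sum is finite and each $a_q$ is bounded together with all its derivatives. We call it *centered* if $a_0=0$, and we put $|a|_l=\sum_q\|a_q\|_{C^l}$. Constants $C$ may depend on the interaction, on the wave vectors $q$ that occur, and on fixed symbols. They never depend on $k_F$ or on time. The particle-hole operators of Ref. [4], smeared with a symbol, are

$$W(a)=\frac1N\sum_{k,q}a_q\big(\hbar(k+\tfrac q2)\big)\,c^\dagger_{k+q}c_k=\frac1N\,d\Gamma(\hat a). \tag{2}$$

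Here $\hat a$ is the Weyl quantization of $a$ and $d\Gamma$ denotes second quantization. The operator $W(a)$ is self-adjoint and $\|W(a)\|\le|a|_0$.

Let $\nu_k$ be $c_k^\dagger c_k$ outside the Fermi Sea and $c_kc_k^\dagger$ inside it. Let $e_k=\frac12\big||k|^2-k_F^2\big|$, so that $e_k\ge\frac14$. We define

$$\mathcal K=\sum_k e_k\nu_k,\qquad K=\frac{\hbar^2}{N}\mathcal K,\qquad E=K+\varepsilon^2 . \tag{3}$$

On $N$-particle states $K$ is the kinetic energy per particle, measured from that of $\Omega$. A particle-hole pair of long wavelength contributes an amount of order $\varepsilon^2$ to it. We say that a family of unit vectors has *low energy* if $\|E\Psi\|\le C\varepsilon^2$. This is our version of the restricted Hilbert space of Ref. [4].

With $D=p\cdot\nabla_x$, the exact commutation relations are

$$i[K,W(a)]=\varepsilon^2W(Da),\qquad i[W(a),W(b)]=\varepsilon^2W(\{a,b\}_\hbar), \tag{4}$$

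where

$$\{a,b\}_\hbar=\frac i\hbar\sum_{q,q'}e^{i(q+q')\cdot x}\Big[a_q(p+\tfrac{\hbar q'}2)\,b_{q'}(p-\tfrac{\hbar q}2)-a_q(p-\tfrac{\hbar q'}2)\,b_{q'}(p+\tfrac{\hbar q}2)\Big]. \tag{5}$$

By Taylor's formula $|\{a,b\}_\hbar|_l\le C|a|_{l+1}|b|_{l+1}$. In the norm $|\cdot|_0$, the bracket (5) differs from $\{a,b\}=\nabla_pa\cdot\nabla_xb-\nabla_xa\cdot\nabla_pb$ by at most $C\hbar|a|_2|b|_2$.

Let $\mu_F$ be the uniform probability measure on $\Sigma_F=\mathbb T^d\times\{|p|\le1\}$. We write $\mu(a)=\int a\,d\mu$. For functions on the Fermi Surface $S=\partial\Sigma_F$, let $(a,b)$ be $d$ times the average of $\bar ab$ over $S$. The divergence theorem gives the Schwinger term

$$\omega(a,b):=\mu_F(\{a,b\})=(a,Db). \tag{6}$$

The replacement of the commutator by (6) rests on two inequalities, valid for all $\psi$:

$$\|W(a)\psi\|+\|W(Da)\psi\|\le C|a|_0\|E^{1/2}\psi\|\qquad(a\text{ centered}), \tag{7}$$

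$$\|(W(a)-\mu_F(a))\psi\|\le C|a|_1\big(\|E^{1/2}\psi\|+\hbar\|\psi\|\big)\qquad(a\text{ arbitrary}). \tag{8}$$

Bounds of pair operators by the kinetic energy come from Ref. [8], and lattice sums like (10) below appear in Ref. [9]. We need the whole operator (2) in every dimension, so we give the proof. Fix $q\ne0$ and let $A=\sum_ku_kc^\dagger_{k+q}c_k$ with $|u_k|\le1+\hbar|k|$. For (7) it is enough to show that

$$\|A\psi\|^2\le Ck_F^{d-2}\langle\psi,(\mathcal K+k_F)\psi\rangle . \tag{9}$$

We split the sum into three parts. In the first, $|k|>2k_F$, and so $|u_k|^2\le C\hbar^2e_k$. The Cauchy-Schwarz inequality over the $N$ particles bounds its squared norm by $N\sum|u_k|^2\langle\nu_k\rangle\le Ck_F^{d-2}\langle\mathcal K\rangle$.

In the second part $|k|\le2k_F$, and $k$ lies outside the shell $\mathcal S=\{k:\big||k|-k_F\big|\le|q|+2\}$. Then $k$ and $k+q$ are on the same side of the Fermi Surface, and both have energy at least $k_F$. This part is a bounded one-body operator on the excitations of such modes. Its norm on $\psi$ is therefore at most $C\|\mathcal N\psi\|$, where $\mathcal N=\sum_{e_k\ge k_F}\nu_k$. For $k_F\le e\le k_F^2$ at most $Ck_F^{d-2}e$ modes have $e_k\le e$, and in any case $\mathcal N\le2N$. Hence $\mathcal N\le Ck_F^{d-2}e+\mathcal K/e$ for every $e>0$. The two operators commute, so optimizing in $e$ gives $\mathcal N^2\le Ck_F^{d-2}\mathcal K$.

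For the third part we count the $k\in\mathcal S$ with $e_k+e_{k+q}\le e$, where $\frac12\le e\le Ck_F$. Let $k_\parallel$ and $k_\perp$ be the components of $k$ along and across $q$. Since $e_k+e_{k+q}\ge|k\cdot q+|q|^2/2|$, we have $|k_\parallel|\le Ce$.

Restrict to a dyadic range $j\le1+|k_\parallel|<2j$. Then $\big||k_\perp|-k_F\big|\le C(1+j^2/k_F)$. The vectors $k_\perp$ form a lattice of rank $d-1$, so at most $Ck_F^{d-2}(1+j^2/k_F)$ of them occur. For each of them $k_\parallel^2$ lies in an interval of length $4e$, which allows at most $C\min(j,e/j)$ values of $k_\parallel$. Summing over $j$ gives at most $Ck_F^{d-2}(e^{1/2}+e^2/k_F)$ points. A dyadic sum over $e$ now yields

$$\sum_{k\in\mathcal S}\frac1{e_k+e_{k+q}}\le Ck_F^{d-2}. \tag{10}$$

In each monomial $c^\dagger_{k+q}c_k$ with $k\in\mathcal S$, select the factor of larger energy. It either destroys or creates an excitation. Accordingly the third part has the form $A_1+A_2^\dagger$, where the selected factor destroys an excitation in every term of $A_1$ and $A_2$. Each mode is selected at most twice. Cauchy-Schwarz and (10) then give $\|A_i\psi\|^2\le Ck_F^{d-2}\langle\mathcal K\rangle$. The commutator $[A_2,A_2^\dagger]$ is the second quantization of an operator of trace norm at most $C|\mathcal S|\le Ck_F^{d-1}$. Hence $\|A_2^\dagger\psi\|^2\le\|A_2\psi\|^2+Ck_F^{d-1}\|\psi\|^2$, which proves (9).

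For (8) only the term $q=0$ remains. It differs from its value in $\Omega$ by at most $|a|_0(\mathcal N+Ck_F^{d-1})/N$. That value is a Riemann sum for $\mu_F(a)$, with error at most $C\hbar|a|_1$.

We now construct the bosons. For centered $a$ put $\Phi(a)=W(a)/\varepsilon$. The exponentials of these operators preserve low energy. Indeed, $W(a)$ is bounded on the domain of $K$. For a unit vector $\psi$ in that domain let $\psi_u=e^{iuW(a)}\psi$. By (4) and (7), the $u$-derivatives of $\langle\psi_u,E\psi_u\rangle$ and of $e^{-iuW(a)}E\psi_u$ are both bounded by $C\varepsilon^2|a|_0\|E^{1/2}\psi_u\|$. Therefore

$$\|E^{1/2}\psi_1\|\le\|E^{1/2}\psi\|+C\varepsilon^2|a|_0,\qquad \|E\psi_1\|^{1/2}\le\|E\psi\|^{1/2}+C\varepsilon^2|a|_0 . \tag{11}$$

Next let $U(s)=e^{-is\Phi(a)}e^{i\Phi(c)}$ with $c=b+sa$. From (4),

$$U'(s)=i\,e^{-is\Phi(a)}\int_0^1(1-v)\,e^{iv\Phi(c)}\,W(\{b,a\}_\hbar)\,e^{i(1-v)\Phi(c)}\,dv .$$

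On a state of low energy, (8) and (11) allow us to replace the middle factor by $\omega(b,a)$, with an error $O(\hbar)$. Integration in $s$ gives the Weyl relation

$$e^{i\Phi(a)}e^{i\Phi(b)}\Psi=e^{i\omega(a,b)/2}e^{i\Phi(a+b)}\Psi+O(\hbar). \tag{12}$$

The overlaps of the coherent states $e^{i\Phi(a)}\Omega$ thus reduce to $f(s)=\langle\Omega,e^{is\Phi(a)}\Omega\rangle$. Its limit is of the familiar Szegő type and has a short derivation. Let $\Pi$ project on the occupied orbitals, let $X=\Pi\hat a(1-\Pi)$, and let $\theta=(N\hbar)^{-1/2}$. Then $\theta\to0$, and $X$ has rank at most $C\theta^{-2}$. Since $\Phi(a)\Omega=\theta\,d\Gamma(X)^\dagger\Omega$,

$$f'(s)=i\theta\,\langle\Omega,e^{is\Phi(a)}d\Gamma(X_s)\Omega\rangle,\qquad X_s=e^{-is\theta\hat a}Xe^{is\theta\hat a}.$$

The vector $d\Gamma(X_s)\Omega$ differs from $\mathrm{tr}(\Pi X_s)\Omega$ by a vector of norm $\|(1-\Pi)(X_s-X)\Pi\|_{HS}\le C\theta\|X\|_{HS}\le C$. Expanding $X_s$ in trace norm gives $\mathrm{tr}(\Pi X_s)=is\theta\|X\|_{HS}^2+O(1)$. Hence $f'=-s\theta^2\|X\|^2_{HS}f+O(\theta)$.

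Now $\|X\|_{HS}^2$ is the sum of $|a_q|^2$ over the pairs with $|k|<k_F<|k+q|$. Every progression $k+\mathbb Zq$ that meets the Fermi Sea contains exactly one such pair, and there are $|q|$ progressions per unit transverse area. So $\theta^2\|X\|_{HS}^2$ is a Riemann sum for $\frac12(a,|D|a)$, where $|D|$ multiplies $a_q$ by $|q\cdot p|$. We obtain

$$\langle\Omega,e^{i\Phi(a)}\Omega\rangle\to e^{-(a,|D|a)/4}. \tag{13}$$

The limiting object is the free Bose field $\phi$ on $S$, with vacuum $|0\rangle$, defined by

$$[\phi(a),\phi(b)]=-i\omega(a,b),\qquad \langle0|e^{i\phi(a)}|0\rangle=e^{-(a,|D|a)/4}. \tag{14}$$

A normal displacement $u$ of the Fermi Surface changes $\mu_F(a)$ by $(a,u)$ to first order. In this sense $e^{i\Phi(b)}\Omega$ is a Fermi Sea whose surface is displaced by $\varepsilon Db$.

For the dynamics we take a Landau Hamiltonian. Per particle it reads

$$H=K+\frac12\sum_\alpha\sigma_\alpha\rho_\alpha^2,\qquad \rho_\alpha=W(g_\alpha), \tag{15}$$

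with finitely many centered symbols $g_\alpha$ and arbitrary real numbers $\sigma_\alpha$. The choices $\cos q\cdot x$ and $\sin q\cdot x$ make $NH$ equal, up to a constant, to the usual mean-field Hamiltonian $-\frac{\hbar^2}2\sum\Delta_j+\frac1N\sum_{i<j}V(x_i-x_j)$. Here $V$ is any real even trigonometric polynomial. Angular harmonics in $p$ give the higher Landau parameters.

The solution of $i\hbar\partial_t\Psi_t=NH\Psi_t$ is $\Psi_t=e^{-itH/\varepsilon^2}\Psi$. We write $W_t(a)$ for the Heisenberg operator, $\dot A=i\varepsilon^{-2}[H,A]$, and $A\circ B=\frac12(AB+BA)$. Eq. (4) gives the exact equation of motion

$$\dot W(a)=W(Da)+\sum_\alpha\sigma_\alpha\,\rho_\alpha\circ W(\{g_\alpha,a\}_\hbar)=W(La)+R(a), \tag{16}$$

where

$$La=Da+\sum_\alpha\sigma_\alpha\omega(g_\alpha,a)g_\alpha,\qquad R(a)=\sum_\alpha\sigma_\alpha\,\rho_\alpha\circ w_\alpha,\qquad w_\alpha=W(\{g_\alpha,a\}_\hbar)-\omega(g_\alpha,a).$$

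By (4), (5) and (8),

$$\|w_\alpha\|\le C|a|_2,\quad \|[\rho_\alpha,w_\alpha]\|\le C\varepsilon^2|a|_2,\quad \|w_\alpha\psi\|\le C|a|_2\big(\|E^{1/2}\psi\|+\hbar\|\psi\|\big). \tag{17}$$

On the Fermi Surface $L=(1+F)D$, where $F=\sum_\alpha\sigma_\alpha g_\alpha(g_\alpha,\cdot)$ is the Landau interaction. The adjoint evolution is the Landau equation for the displacement,

$$\partial_tu+p\cdot\nabla_x(u+Fu)=0 . \tag{18}$$

We regard $L$ as a bounded operator on the functions in $L^2(S)$ whose wave vectors lie in a fixed finite set that excludes $q=0$. On wave vectors absent from the $g_\alpha$ it is just $D$. Our results are stated in terms of numbers $\gamma>\beta>0$ and an operator $P$, possibly zero, such that

$$\|e^{tL}-e^{\gamma t}P\|\le Ce^{\beta t},\qquad t\ge0 . \tag{19}$$

For any interaction, (19) holds with $P=0$ once $\gamma$ exceeds the real parts of the spectrum of $L$. If $1+F>0$, then $e^{tL}$ preserves the form $(a,(1+F)^{-1}a)$, and every $\gamma>0$ will do. For unstable liquids we have the following criterion.

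*Suppose that $F$ commutes with $p\to-p$, and that $1+F$ is strictly positive on one parity sector and has a negative eigenvalue on the other. Then (19) holds with $P\neq0$.*

This covers every unstable pair potential, since $F$ then vanishes on odd functions. It also covers instabilities in any set of even harmonics, such as the nematic one.

To prove it, note that $D$ and $L$ exchange the two sectors. On the stable sector $L^2$ is self-adjoint for the scalar product $(\cdot,(1+F)^{-1}\cdot)$, with quadratic form $-(Da,(1+F)Da)$. This form is nonpositive on a subspace of finite codimension. It is positive somewhere, because the range of $D$ is dense in the other sector. The positive spectrum of $L^2$ is therefore a finite nonempty set of eigenvalues. Let $\gamma^2$ be the largest.

The spectral theorem, applied to $e^{tL}=\cosh(t\sqrt{L^2})+L\sinh(t\sqrt{L^2})/\sqrt{L^2}$, gives (19) on the stable sector. For a top eigenvector $a$ we find $Pa=\frac12(a+La/\gamma)$, which is nonzero because its two terms have opposite parity. On the other sector (19) follows from $e^{tL}a=a+\int_0^te^{sL}La\,ds$.

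Whenever (19) holds, $P$ is a real projection on $\ker(L-\gamma)$ that commutes with $L$. An element of this kernel satisfies $\zeta=\sum_\alpha\sigma_\alpha\omega(g_\alpha,\zeta)(\gamma-D)^{-1}g_\alpha$. This formula shows that the kernel has a finite dimension $m$. It also extends $\zeta$ off $S$ to a centered symbol with $L\zeta=\gamma\zeta$. We always use this extension, and we fix a real basis $\zeta_1,\dots,\zeta_m$.

Off the surface the linear evolution is given by

$$e^{tL}a=e^{tD}a+\sum_\alpha\sigma_\alpha\int_0^t\omega(g_\alpha,e^{sL}a)\,e^{(t-s)D}g_\alpha\,ds .$$

The coefficients $\omega$ involve only values on $S$, and $|e^{tD}a|_l\le C(1+|t|)^l|a|_l$. Inserting (19) we get, for centered $a$,

$$|e^{tL}a-e^{\gamma t}Pa|_l\le C_l\,e^{\beta t}|a|_l . \tag{20}$$

Finally, $\omega(La,b)+\omega(a,Lb)=0$ implies $2\gamma\,\omega(\zeta_i,\zeta_j)=0$. The boson operators $Z_j=\phi(\zeta_j)$, which are the amplitudes of the fastest modes, therefore commute.

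We come to the energy estimate. *Under (19), every unit vector $\Psi$ in the domain of $K$ satisfies*

$$\langle\Psi_t,E\Psi_t\rangle\le Ce^{2\gamma t}\|E\Psi\|,\qquad t\ge0. \tag{21}$$

A direct use of Gronwall's inequality would give an unspecified rate, and that would not reach the time at which the instability becomes macroscopic. We proceed instead as follows. Let $y_\alpha(\tau)=e^{\tau L}(g_\alpha-Pg_\alpha)$ and $Y_\alpha(\tau)=W(y_\alpha(\tau))$. By (20), $|y_\alpha(\tau)|_2\le Ce^{\beta\tau}$. Hence

$$Q=\sum_jW(\zeta_j)^2+\sum_\alpha\int_0^\infty e^{-2\gamma\tau}\,Y_\alpha(\tau)^2\,d\tau \tag{22}$$

is a bounded operator that preserves the domain of $K$, and $0\le Q\le CE$ by (7). Eq. (16) gives $\dot Y_\alpha=\partial_\tau Y_\alpha+R(y_\alpha)$. An integration by parts in $\tau$ then leads to

$$\dot Q=2\gamma Q-\sum_\alpha Y_\alpha(0)^2+\mathcal R,\qquad \mathcal R=2\sum_jW(\zeta_j)\circ R(\zeta_j)+2\sum_\alpha\int_0^\infty e^{-2\gamma\tau}\,Y_\alpha\circ R(y_\alpha)\,d\tau . \tag{23}$$

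By (7) and the first two bounds in (17), $\|R(a)\psi\|\le C|a|_2\|E^{1/2}\psi\|$. In particular $\pm\dot Q\le CE$.

The operator $Q$ controls the interaction energy. For $\tau\le1$, (7) gives $\|Y_\alpha(0)\psi\|\le\|Y_\alpha(\tau)\psi\|+C\tau\|E^{1/2}\psi\|$. We square this, average over $0\le\tau\le\tau_0$, and use $\rho_\alpha=W(Pg_\alpha)+Y_\alpha(0)$. The result is $\rho_\alpha^2\le C\tau_0^{-1}Q+C\tau_0^2E$. For a small fixed $\tau_0$ there is thus a constant $M$ with $\frac12\sum|\sigma_\alpha|\rho_\alpha^2\le MQ+\frac12E$. Our Lyapunov operator is

$$G=H+\varepsilon^2+MQ,\qquad \tfrac12E\le G\le CE . \tag{24}$$

It is a bounded perturbation of $K$, and so it is self-adjoint on the same domain.

The remainder $\mathcal R$ is of higher order than $G$. To see this, let $A$ be either $E$ or $G$, and let $\rho$ be one of the $\rho_\alpha$. From (4), (7) and the identity $[Y^2,\rho]=2[Y,\rho]Y+[Y,[Y,\rho]]$ we get $\|[A,\rho]\psi\|\le C\varepsilon^2\|A^{1/2}\psi\|$. Since $\rho^2\le CA$,

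$$\|A^{1/2}\rho\psi\|^2=\langle\rho^2\psi,A\psi\rangle+\langle\rho\psi,[A,\rho]\psi\rangle\le C\|A^{1/2}\rho\psi\|\,\|A\psi\|+C\varepsilon^2\|A^{1/2}\psi\|^2 .$$

Because $A\ge\varepsilon^2/2$, it follows that

$$\|A^{1/2}\rho\psi\|\le C\|A\psi\| . \tag{25}$$

With $A=E$ this gives $\|\rho^2\psi\|\le C\|E\psi\|$, and hence $\|H\psi\|\le C\|E\psi\|$. With $A=G$, together with (17), it gives $\|R(a)\psi\|\le C|a|_2(\|G\psi\|+\hbar\|G^{1/2}\psi\|)$. Therefore

$$|\langle\psi,\mathcal R\psi\rangle|\le C\|G^{1/2}\psi\|\big(\|G\psi\|+\hbar\|G^{1/2}\psi\|\big). \tag{26}$$

Now fix $t\le1/\hbar$. For $0\le s\le t$ define

$$\eta=e^{2\gamma(s-t)},\qquad \xi=(\eta+G)^{-1}\Psi_s,\qquad I(s)=\Big\langle\Psi_s,\frac G{\eta+G}\Psi_s\Big\rangle .$$

The derivative of a resolvent has no ordering ambiguity, and we find

$$I'(s)=\eta\,\langle\xi,(\dot G-2\gamma G)\xi\rangle\le M\eta\,\langle\xi,\mathcal R\xi\rangle-2\gamma\eta\,\langle\xi,H\xi\rangle . \tag{27}$$

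The growth of $\eta$ has cancelled the term $2\gamma Q$ of (23). By the spectral theorem $\eta\|G^{1/2}\xi\|^2\le I$ and $\|G\xi\|^2\le I$. By (26), the first term on the right is then at most $C(\eta^{1/2}+\hbar)I$.

For the second term we use

$$[H,(\eta+G)^{-1}]=i\varepsilon^2(\eta+G)^{-1}\dot G\,(\eta+G)^{-1}.$$

This operator has norm at most $C\varepsilon^2/\eta$, because $\pm\dot G\le CG$. Since $\|H\Psi_s\|$ is conserved, we get $\|H\xi\|\le C\|E\Psi\|/\eta$. Also $\|\xi\|\le1/\eta$. Altogether

$$I'\le C(\eta^{1/2}+\hbar)\,I+C\|E\Psi\|/\eta,\qquad I(0)\le Ce^{2\gamma t}\|E\Psi\| .$$

The integral of $\eta^{1/2}+\hbar$ over $[0,t]$ is at most $1/\gamma+1$. Gronwall's inequality therefore gives $I(t)\le Ce^{2\gamma t}\|E\Psi\|$.

It remains to pass from $I$ to $E$. Inversion reverses operator inequalities, so $\rho_\alpha^2\le CG$ implies $\rho_\alpha^2/(C+\rho_\alpha^2)\le G/(1+G)$. As $\rho_\alpha$ is bounded, $\langle\rho_\alpha^2\rangle_t\le CI(t)$. Conservation of energy gives $\langle K\rangle_t\le\langle H\rangle_0+CI(t)$, which is (21). For $t>1/\hbar$, (21) follows from $\langle K\rangle_t\le\langle H\rangle_0+C$, since $\varepsilon^2e^{2\gamma t}$ is then bounded below.

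We can now compare the fermions with the bosons. Let $\delta(t)=\varepsilon e^{\gamma t}$.

*Assume (19). For every $\Psi$ of low energy, every centered $a$, and all $t,\lambda\ge0$,*

$$\big\|\big(e^{i\lambda W_t(a)}-e^{i\lambda W(e^{tL}a)}\big)\Psi\big\|^2\le C\,\big(1+\lambda\delta(t)\big)^3\,\big(\delta(t)+\hbar t\big). \tag{28}$$

For the proof put $\Lambda=1+\lambda\delta(t)$, $X(s)=\lambda W(e^{(t-s)L}a)$, $\Psi'=e^{iX(0)}\Psi$, and $f(s)=\langle\Psi'_s,e^{iX(s)}\Psi_s\rangle$. The left side of (28) equals $2\,\mathrm{Re}\,(f(0)-f(t))$. By (16) the linear terms cancel in the derivative, and

$$f'(s)=i\lambda\int_0^1\big\langle e^{-iuX(s)}\Psi_s',\;R(e^{(t-s)L}a)\,e^{i(1-u)X(s)}\Psi_s\big\rangle\,du .$$

By (20), $\lambda|e^{(t-s)L}a|_2\le C\Lambda/\delta(s)$. By (11), $\|E\Psi'\|\le C\Lambda^2\varepsilon^2$. By (21) and (11), both unit vectors on which $R$ is evaluated have $\|E^{1/2}\cdot\|\le C\Lambda\delta(s)$. In each term of $R$ we let $\rho_\alpha$ act on one of them and $w_\alpha$ on the other. Then (7) and (17) give $|f'(s)|\le C\Lambda^3(\delta(s)+\hbar)$, and integration proves (28).

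With $\lambda=1/\varepsilon$ and fixed $t$, eqs. (12), (13) and (28) show that $W_t(a)/\varepsilon$ becomes the free field $\phi(e^{tL}a)$. This is the statement of Ref. [4], now for every interaction (15). In a stable liquid $\gamma$ is arbitrarily small, so the error in (28) vanishes for $t$ up to any multiple of $\ln k_F$.

From here on we assume $P\ne0$. The field then has size $\delta(t)$, and the natural choice is $\lambda=1/\delta(t)$. The error vanishes whenever $T_*-t\to\infty$, where

$$T_*=\frac1\gamma\ln\frac1\varepsilon=\frac{\ln(Nk_F)}{2\gamma}=\frac{d+1}{2\gamma}\ln k_F+O(1). \tag{29}$$

To go further we need the nonlinear Landau equation for a probability measure on phase space,

$$\frac d{ds}\mu_s(a)=\mu_s(\{h_{\mu_s},a\}),\qquad h_\mu=\frac{p^2}2+\sum_\alpha\sigma_\alpha\,\mu(g_\alpha)\,g_\alpha . \tag{30}$$

Its vector field is globally Lipschitz, and the standard theory of the Vlasov equation applies [18]. Every weak solution is transported by the flow of its own Hamiltonian. Solutions exist for all positive and negative times, are unique, and depend continuously on their data. We use the distance $\mathrm{dist}(\mu,\mu')=\sup\{\mu(a)-\mu'(a):\mathrm{Lip}\,a\le1\}$.

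*For each $z\in\mathbb R^m$ there is exactly one solution $\mu^z_s$ of (30) such that*

$$\mathrm{dist}(\mu^z_s,\mu_F)=O(e^{\gamma s}),\qquad e^{-\gamma s}\mu_s^z(\zeta_j)\to z_j\qquad(s\to-\infty). \tag{31}$$

*It is the uniform measure on the image $\Sigma^z_s$ of $\Sigma_F$ under a smooth canonical transformation. For each $s$, the map $z\mapsto\mu_s^z$ is continuous and injective.*

The surfaces $\partial\Sigma^z_s$ are the histories we are looking for. We construct them by the Lyapunov-Perron method, and we prove uniqueness in a larger class. Fix $\kappa$ with $\max(\beta,\gamma/2)<\kappa<\gamma$. Fix also a sequence of compactly supported symbols $b_i$ that approximates every $C^1_c$ function in the $C^1$ norm, with supports in a common compact set. We will show that a solution is one of the $\mu^z$ as soon as, for all $\alpha$ and $i$,

$$\int_{-\infty}^0e^{-\kappa s}|\mu_s(g_\alpha)|\,ds<\infty,\qquad \mu_{-n}(e^{nD}b_i)\to\mu_F(b_i)\quad(n\in\mathbb N,\ n\to\infty). \tag{32}$$

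Clearly (31) implies (32).

Let $r=(r_\alpha(u))$ be a continuous function with $e^{-\kappa u}|r(u)|$ integrable at $-\infty$. Let $\chi^r_s$ be the flow, from $u=-\infty$ to $u=s$, of the Hamiltonian $\sum\sigma_\alpha r_\alpha(u)\,e^{(u-s)D}g_\alpha$. All derivatives of this Hamiltonian are integrable in $u$, so $\chi^r_s$ is a smooth canonical transformation. Let $\mu_s[r]$ be the image of $\mu_F$ under it.

This is the interaction picture for (30), with the mean fields $\mu(g_\alpha)$ replaced by the given functions $r_\alpha$. Since $\mu_F$ is invariant under free motion, $\mu_s[r]$ solves that linear equation. It is the only solution that satisfies the second condition in (32). For $s$ bounded above it is supported in a fixed ball of momenta, so the growth of $D$ in $p$ plays no role below. Gronwall's inequality for the two flows gives

$$\mathrm{dist}(\mu_s[r],\mu_s[r'])\le C\exp\Big(C\!\int_{-\infty}^s\!(1+s-u)^2|r'|\,du\Big)\int_{-\infty}^s(1+s-u)\,|r-r'|\,du . \tag{33}$$

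Suppose that $\mu$ solves (30) and satisfies (32), and put $r_\alpha(s)=\mu_s(g_\alpha)$. Then $\mu=\mu[r]$. Eq. (33) with $r'=0$ shows that $\mathrm{dist}(\mu_s,\mu_F)$, and hence $r(s)$, is $o(e^{\kappa s})$. For centered $a$, (30) reads

$$\frac d{ds}\mu_s(a)=\mu_s(La)+B^r_s(a),\qquad B_s^r(a)=\sum_\alpha\sigma_\alpha r_\alpha(s)\,(\mu_s[r]-\mu_F)(\{g_\alpha,a\}),$$

and $|B^r_s(a)|\le C|a|_2e^{2\kappa s}$ for $s\le0$. Since $2\kappa>\gamma$, the limits $z_j$ in (31) exist.

Extend $z$ linearly to the span of the $\zeta_j$. By (20), and because $\kappa>\beta$, we have $\mu_u(e^{(s-u)L}a)\to e^{\gamma s}z(Pa)$ as $u\to-\infty$. Duhamel's formula therefore gives

$$r_\alpha(s)=\ell_s^r(g_\alpha),\qquad \ell^r_s(a):=e^{\gamma s}z(Pa)+\int_{-\infty}^sB^r_u(e^{(s-u)L}a)\,du . \tag{34}$$

We solve (34) on $(-\infty,s_0]$ in the norm $\|r\|=\sup_{s\le s_0}e^{-\kappa(s-s_0)}|r(s)|$. In the unit ball, (33) implies

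$$|B^r_u(a)-B^{r'}_u(a)|\le C|a|_2\,e^{2\kappa(u-s_0)}\,(\|r\|+\|r'\|)\,\|r-r'\| .$$

By (20), the integral in (34) then has Lipschitz constant at most $\frac12$ on a small ball whose radius does not depend on $s_0$. The first term has norm at most $C|z|e^{\gamma s_0}$. For $s_0$ sufficiently negative, (34) thus has exactly one solution in that ball, and it depends continuously on $z$. Any $r=o(e^{\kappa s})$ lies in the ball once $s_0$ is negative enough. This proves uniqueness.

For existence, let $r$ be the fixed point. Differentiating (34) gives

$$\frac d{ds}\ell^r_s(a)=\ell^r_s(La)+B_s^r(a)=\ell^r_s(Da)+\sum_\alpha\sigma_\alpha r_\alpha(s)\,\mu_s[r](\{g_\alpha,a\}).$$

On centered symbols the difference $\ell_s^r-\mu_s[r]$ therefore evolves by free motion. It decays exponentially as $s\to-\infty$, while $e^{tD}$ grows only polynomially, so it vanishes. Hence $r_\alpha(s)=\mu_s[r](g_\alpha)$, and $\mu[r]$ solves (30). Eq. (34) shows that $r=O(e^{\gamma s})$, and (31) follows. The flow of (30) continues the solution past $s_0$. Injectivity in $z$ follows from uniqueness backward in time.

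The operators $Z=(Z_1,\dots,Z_m)$ commute, so we may substitute them for $z$ in the bounded continuous function $\mu^z_s(b)$. This leads to our main result.

*Assume (19) with $P\ne0$. As $k_F\to\infty$,*

$$e^{iW_t(a)/\varepsilon}\longrightarrow e^{i\phi(e^{tL}a)},\qquad W_{T_*+s}(b)\longrightarrow\mu^Z_s(b)=\frac1{|\Sigma_F|}\int_{\Sigma_s^Z}b\,dx\,dp, \tag{35}$$

*in the following sense. The expectation in $\Omega$ of any finite product of the fermion operators, taken in any order, converges to the vacuum expectation of the corresponding product of boson operators. The centered symbols $a$, the symbols $b$, and the times $t\ge0$ and $s\in\mathbb R$ are fixed, and they may differ from factor to factor.*

We first prove this at a single time. To a finite superposition $\psi=\sum_nc_ne^{i\phi(a^{(n)})}|0\rangle$ associate the fermion state $J\psi=\sum_nc_ne^{i\Phi(a^{(n)})}\Omega$. By (12) and (13), $J$ preserves scalar products in the limit. Let $\|\psi\|=1$ and $\Psi=J\psi/\|J\psi\|$. By (11) this state has low energy.

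Following the use of Husimi measures in Ref. [19], we measure the position and momentum of every particle in the state $\Psi_{T_*+s}$. For this we use the one-particle vectors

$$|x,p\rangle=(\pi\hbar)^{-d/4}\sum_ke^{-|\hbar k-p|^2/2\hbar-ik\cdot x}\,|k\rangle,$$

which resolve the identity with the measure $dx\,dp/(2\pi)^d$. Let $\mathbb P_s^\hbar$ be the law of the empirical measure $\mu=N^{-1}\sum_j\delta_{(x_j,p_j)}$ of the outcomes. Comparison of matrix elements shows that $\int b\,|x,p\rangle\langle x,p|\,dx\,dp/(2\pi)^d=\hat b+O(\hbar^{1/2})$ in norm. In a product of averages, terms in which a particle index repeats contribute $O(1/N)$. Thus, for any symbols $b,b',\dots$,

$$\int\mu(b)\mu(b')\cdots\,d\mathbb P^\hbar_s=\langle\Psi_{T_*+s},W(b)W(b')\cdots\Psi_{T_*+s}\rangle+O(\hbar^{1/2}). \tag{36}$$

Conservation of energy bounds $\int\mu(|p|^2)\,d\mathbb P_s^\hbar$, so these laws are tight. For products of the symbols $b_i$, eq. (16) shows that the expectation in (36) is Lipschitz in $s$, uniformly in $k_F$. Such moments determine the law. Along a subsequence, $\mathbb P^\hbar_s$ therefore converges to a law $\mathbb P_s$ for every $s$.

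Apply (16) and the Leibniz rule to a product of the $W(b_i)$, integrate in time, and pass to the limit using (36). For every polynomial $f$ in finitely many of the coordinates $\mu(b_i)$ we obtain

$$\frac d{ds}\int f\,d\mathbb P_s=\int\sum_i\partial_if\;\mu(\{h_\mu,b_i\})\,d\mathbb P_s . \tag{37}$$

The coordinates are bounded, so (37) extends to smooth $f$.

We now use the superposition principle in $\mathbb R^{\mathbb N}$ (Ref. [20], Theorem 7.1). It concerns a weakly continuous family of probability measures on a bounded time interval, which solves the continuity equation for a Borel vector field with integrable components, tested on smooth functions of finitely many coordinates. It states that these measures are the marginals of a probability measure on integral curves of the field.

The coordinates $\mu(b_i)$ embed the measures of mass at most one as a compact subset of $\mathbb R^{\mathbb N}$. By continuity, almost every curve stays in this subset. Such a curve is a weak solution of (30), and so it is determined by its value at any one time. We conclude that $\mathbb P_s$ is the image of $\mathbb P_0$ under the flow of (30). In other words, there is a random solution $\mu_s$, defined for all $s\in\mathbb R$, whose law at each time is $\mathbb P_s$.

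The exact rate in (21) now identifies this solution. By (8), (21) and (36),

$$\mathbb E\,|\mu_s(b)-\mu_F(b)|^2\le C|b|_1^2\,e^{2\gamma s}. \tag{38}$$

Taking $b=g_\alpha$ and using $\kappa<\gamma$, we get the first condition in (32) almost surely. Taking $b=e^{nD}b_i$ and $s=-n$, and summing over $n$, we get the second. Hence $\mu_s=\mu^z_s$ for a random vector $z$.

To find its law, apply (28) with $a=\sum_jv_j\zeta_j$, $t=T_*+s$ and $\lambda=e^{-\gamma s}$. Then $\lambda\delta(t)=1$ and $\lambda W(e^{tL}a)=\Phi(a)$. In the limit $k_F\to\infty$,

$$\Big|\mathbb E\exp\Big(i\sum_jv_je^{-\gamma s}\mu_s(\zeta_j)\Big)-\langle\psi,e^{iv\cdot Z}\psi\rangle\Big|\le Ce^{\gamma s/2}.$$

Letting $s\to-\infty$ shows that $z$ is distributed as the outcome of a measurement of $Z$ in the state $\psi$. The limit is thus independent of the subsequence.

By (36) and polarization, the matrix elements of $W_{T_*+s}(b)$ and of its square between vectors $J\psi$ converge to those of $\mu^Z_s(b)$ and its square. To pass to products, say that fermion vectors $\Psi^\hbar$ converge to a boson vector $\psi$ if $\|\Psi^\hbar-J\psi'\|\to\|\psi-\psi'\|$ for every finite superposition $\psi'$.

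Expanding the squared norm shows that $W_{T_*+s}(b)J\psi$ converges to $\mu_s^Z(b)\psi$. The operators are uniformly bounded and the finite superpositions are dense. Hence $W_{T_*+s}(b)\Psi^\hbar$ converges to $\mu^Z_s(b)\psi$ whenever $\Psi^\hbar$ converges to $\psi$. By (12) and (28), the same holds for the exponentials in (35). Applying the factors one at a time completes the proof.

For a system that starts in the Fermi Sea, $Z$ is Gaussian with the positive definite covariance $\Gamma_{ij}=\frac12(\zeta_i,|D|\zeta_j)$. Eq. (35) then becomes

$$\Big\langle\Omega,\prod_nW_{T_*+s_n}(b^{(n)})\,\Omega\Big\rangle\longrightarrow\int\frac{d^mz\;e^{-z\cdot\Gamma^{-1}z/2}}{\sqrt{\det2\pi\Gamma}}\;\prod_n\frac1{|\Sigma_F|}\int_{\Sigma^z_{s_n}}b^{(n)}\,dx\,dp . \tag{39}$$

The sum over the histories of the Fermi Surface has reduced to an ordinary integral with a positive weight. The proof also shows what a single measurement of all the particles finds. It finds a uniformly filled region $\Sigma_s^z$ with a smooth boundary, whose shape varies from one run to the next.

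It follows that the time (29) is sharp. At $t=T_*+s$ the operator $W_t(\zeta_j)$ is bounded by $|\zeta_j|_0$. Its linear approximation $e^{\gamma s}\Phi(\zeta_j)$ has a nondegenerate Gaussian limit. So for every fixed $s$ there is a $\lambda$ for which the left side of (28) does not tend to zero.

Hartree-Fock theory fails at the same time. As long as $T_*-t\to\infty$, (8) and (21) show that every $W_t(b)$ concentrates at $\mu_F(b)$. At $T_*+s$ some $W_t(b)$ has a variance of order one, because $z\mapsto\mu^z_s$ is continuous and injective. In any Slater determinant that variance is at most $|b|_0^2/N$.

As an example, take a pair potential $V=\sum_q\hat V_qe^{iq\cdot x}$, for which the Landau parameter is $F_q=d\,\hat V_q$. Solving the rank-one problem gives

$$(\lambda-L)^{-1}e^{iq\cdot x}=\frac{e^{iq\cdot x}}{(\lambda-iq\cdot p)\,\Delta_q(\lambda)},\qquad \Delta_q(\lambda)=1+F_q\Big\langle\frac{(q\cdot p)^2}{\lambda^2+(q\cdot p)^2}\Big\rangle, \tag{40}$$

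where the brackets denote the average over $|p|=1$. The function $\Delta_q$ has a positive zero $\gamma_q$ exactly when $F_q<-1$, and $\gamma=\max_q\gamma_q$. In two dimensions $\gamma_q=|q|(|F_q|-1)/\sqrt{2|F_q|-1}$.

For a fastest wave vector, the density wave along a history starts as $\mu^z_s(e^{iq\cdot x})\sim z_qe^{\gamma s}$. The residue of (40) and the covariance $\Gamma$ give

$$\mathbb E|z_q|^2=\frac{d}{2\Delta_q'(\gamma)^2}\Big\langle\frac{|q\cdot p|}{\gamma^2+(q\cdot p)^2}\Big\rangle . \tag{41}$$

Both the waiting time and the distribution of the patterns are therefore fixed by the Hamiltonian, with no adjustable noise.

In summary, we have proved that the particle-hole operators of a mean-field Fermi liquid obey the bosonized Landau dynamics in every dimension $d\ge2$. For a Pomeranchuk instability we have found the time at which this ceases to be true, and the nonlinear bosonization formula that replaces it. The volume is fixed throughout, and the interaction has finite rank. The approximation concerns Heisenberg operators and their correlations, and we do not construct the many-body wave function. Eq. (35) holds for each fixed $s$, with no rate of convergence. It requires (19) with $P\neq0$, which excludes a fastest mode that oscillates or belongs to a nontrivial Jordan block. Those cases, and the limit of infinite volume, are not treated here.

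---

[1] S. Tomonaga, Prog. Theor. Phys. **5**, 544 (1950); D. C. Mattis and E. H. Lieb, J. Math. Phys. **6**, 304 (1965).

[2] A. Luther, Phys. Rev. B **19**, 320 (1979).

[3] F. D. M. Haldane, Varenna lectures (1992), arXiv:cond-mat/0505529; A. Houghton and J. B. Marston, Phys. Rev. B **48**, 7790 (1993).

[4] A. H. Castro Neto and E. Fradkin, Phys. Rev. Lett. **72**, 1393 (1994).

[5] D. V. Khveshchenko, Phys. Rev. B **52**, 4833 (1995); L. V. Delacrétaz, Y.-H. Du, U. Mehta and D. T. Son, Phys. Rev. Research **4**, 033131 (2022); S. Chen and L. V. Delacrétaz, arXiv:2510.07583; Y.-H. Du, arXiv:2612.25080.

[6] H. Narnhofer and G. L. Sewell, Commun. Math. Phys. **79**, 9 (1981); H. Spohn, Math. Methods Appl. Sci. **3**, 445 (1981).

[7] N. Benedikter, M. Porta and B. Schlein, Commun. Math. Phys. **331**, 1087 (2014).

[8] C. Hainzl, M. Porta and F. Rexze, Commun. Math. Phys. **374**, 485 (2020).

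[9] N. Benedikter, P. T. Nam, M. Porta, B. Schlein and R. Seiringer, Invent. Math. **225**, 885 (2021); M. R. Christiansen, C. Hainzl and P. T. Nam, arXiv:2106.11161; G. Casadei and S. Lill, arXiv:2601.00750; N. Benedikter, S. Lill, M. Porta and B. Schlein, arXiv:2610.25262.

[10] N. Benedikter, P. T. Nam, M. Porta, B. Schlein and R. Seiringer, Ann. Henri Poincaré **23**, 1725 (2022), arXiv:2103.08224.

[11] I. Ya. Pomeranchuk, Sov. Phys. JETP **8**, 361 (1959).

[12] C. J. Pethick and D. G. Ravenhall, Ann. Phys. (N.Y.) **183**, 131 (1988).

[13] A. H. Guth and S.-Y. Pi, Phys. Rev. D **32**, 1899 (1985).

[14] S. Ayik, Phys. Lett. B **658**, 174 (2008); S. Ayik, N. Er, O. Yilmaz and A. Gokalp, arXiv:0808.0083.

[15] T. Paul, arXiv:0901.3200; R. Schubert, R. O. Vallejos and F. Toscano, arXiv:1112.4056.

[16] D. Han-Kwan and T. T. Nguyen, J. Stat. Phys. **162**, 1639 (2016).

[17] Y. Guo and W. A. Strauss, Commun. Pure Appl. Math. **48**, 861 (1995).

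[18] R. L. Dobrushin, Funct. Anal. Appl. **13**, 115 (1979).

[19] S. Fournais, M. Lewin and J. P. Solovej, Calc. Var. Partial Differ. Equ. **57**, 105 (2018).

[20] L. Ambrosio and D. Trevisan, Anal. PDE **7**, 1179 (2014).
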